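\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\K{\mathbb K}
\newcommand\hor{\mathfrak h}
\newcommand\im{\mathfrak i}
\newcommand\ep{\varepsilon}
\newcommand\la{\lambda}
\newcommand\bd{\partial}
\newcommand\Hol{\mathcal O}
\newcommand\Div{\mathsf D}
\newcommand\Push{\mathsf P}
\newcommand\Area{\operatorname{\sf Area}}
\newcommand\supp{\operatorname{\sf supp}}
\newcommand\lle{\preccurlyeq}
\newcommand\AND{\quad\text{and}\quad}

\numberwithin{equation}{section}
\newtheoremstyle{mythm}{9pt}{9pt}{\itshape}{0pt}{\bfseries}{}{ }
  {\thmnumber{(#2)}\thmname{ #1}\thmnote{ #3}}
\newtheoremstyle{mydef}{9pt}{9pt}{\normalfont}{0pt}{\bfseries}{}{ }
  {\thmnumber{(#2)}\thmname{ #1}\thmnote{ #3}}
\theoremstyle{mythm}
\newtheorem{thm}[equation]{Theorem.}
\newtheorem{pro}[equation]{Proposition.}
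\newtheorem{lem}[equation]{Lemma.}
\newtheorem{cor}[equation]{Corollary.}
\theoremstyle{mydef}
\newtheorem{dfn}[equation]{Definition.}
\newtheorem{rmk}[equation]{Remark.}

\begin{document}
\title{Dehn functions of metabelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 20F16, 20F05}
\keywords{Dehn function, metabelian group, horocyclic product,
Bieri-Strebel invariant, amoeba}

\begin{abstract}
Let $G$ be a finitely presented extension of an abelian group $A$ by $\Z^d$.
A place of $G$ is a zero of the annihilator of the module $A$, either in $\C$
or in a non-archimedean valued field. Places give rise to affine actions on
hyperbolic spaces and trees, and two places are called opposite when these
combine to an action on a horocyclic product. We show that the Dehn function
of $G$ is at most exponential, and that it is exponential precisely when there
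are opposite places. When there are none, it is polynomially bounded, provided
that all torsion points of the complex zero set are isolated. It follows that
every finitely generated metabelian group embeds in a finitely presented
metabelian group with polynomially bounded Dehn function. The proviso cannot
be dropped: we construct a finitely presented metabelian group whose Dehn
function is subexponential, but at least $\exp(n^{4/5})$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Let $G$ be a group with a finite presentation. A word in the generators is
\emph{null} if it represents $1$. Its \emph{area} is the least number of
conjugates of relators and their inverses of which it is the product in the
free group. The \emph{Dehn function} $\delta_G(n)$ is the largest area of a
null word of length at most $n$. Write $f\lle g$ if
$f(n)\le Cg(Cn+C)+Cn+C$ for some $C$, and $f\approx g$ if $f\lle g\lle f$.
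Up to $\approx$, the Dehn function does not change when we pass to another
finite presentation or to a subgroup of finite index.

When $G$ is finitely generated and metabelian, we may therefore suppose that
there is an exact sequence, split or not,
\begin{equation}\label{ext}
1\to A\to G\xrightarrow{\ \pi\ }\Z^d\to 1\,,\qquad A\ \text{abelian},\quad d\ge1\,.
\end{equation}
(We disregard finite groups.) Conjugation makes $A$ a finitely generated
module over $\Lambda=\Z[t_1^{\pm1},\dots,t_d^{\pm1}]$. Let $I\subset\Lambda$
be its annihilator. A \emph{place} of $G$ is a zero $z\in(\K^*)^d$ of $I$,
where $\K$ is either $\C$ with its usual absolute value, or any field with a
non-archimedean absolute value. The complex places form an algebraic set
$V\subset(\C^*)^d$. We put
\begin{equation}\label{hor}
\hor(z)=\bigl(\log|z_1|,\dots,\log|z_d|\bigr)\in\R^d\,.
\end{equation}
Two vectors are \emph{opposite} if they are non-zero and one is a negative
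multiple of the other. Two places $z,z'$ are opposite if $\hor(z)$ and
$\hor(z')$ are.

The model for these definitions is the work of {\sc Bartholdi, Neuhauser and
Woess}~\cite{BNW}. They let a group of affine matrices over a ring of Laurent
polynomials act on one tree for each valuation, and identify its Cayley graph
with the \emph{horocyclic product} of those trees, where the Busemann
functions add up to zero. Finiteness properties are then read off from the
octahedra of that product. With two trees the octahedra are squares, which
prevent the lamplighter group from being finitely presented. Products of
valuation trees also appear in earlier work of {\sc \AA berg}~\cite{Ab};
see {\sc Kochloukova and Sidki}~\cite{KoSi} for a comparison. For a general
metabelian group there are infinitely many places, and a complex place
contributes a hyperbolic space instead of a tree. We shall see that the
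squares in the horocyclic products of two such factors govern the Dehn
function.

Finite presentability of $G$ was characterized by {\sc Bieri and
Strebel}~\cite{BS1}. Much less has been known about the Dehn function. The
best general estimate of which we are aware is due to {\sc Wang}~\cite{Wa},
who proved $\delta_G(n)\lle 2^{n^{2d}}$ and asked whether an exponential bound
always holds. {\sc Kassabov and Riley}~\cite{KaRi} showed that Baumslag's
group $\Z[t^{\pm1},(1+t)^{-1}]\rtimes\Z^2$ has exponential Dehn function. With
coefficients in a finite prime field, when the Cayley graph is a horocyclic
product of three trees, {\sc Cornulier and Tessera}~\cite{CT1} found it to be
quadratic. The same authors proved in \cite{CT2} that the Dehn function of a
connected Lie group or a polycyclic group is either exponential or
polynomially bounded. Their upper bounds use Lie groups over finitely many
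local fields, which are not available for a general module $A$.

Our aim is to treat all finitely presented metabelian groups.

In \S\ref{places}, we state the main result, Theorem~\ref{main}. The Dehn
function is \emph{always at most exponential}, which answers Wang's question.
It is exponential \emph{if and only if} there are opposite places. If there
are none, and all torsion points of $V$ are isolated, then it is polynomially
bounded. In the same section we prove the lower bound by means of the squares
mentioned above.

In \S\ref{laurent}, we consider two operations on Laurent polynomials:
dividing by the relations of $A$, and pushing the support into a half-space.
In both cases we first find a real solution with small coefficients and an
integral solution with large ones. Rounding then yields a solution that is
both small and integral.

In \S\ref{filling}, we deduce the upper bounds. We introduce a presentation of
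$G$ at every scale $r$, and carry out the induction of \cite{BS1} uniformly
in~$r$. This allows us to fill each relator at scale $2r$ with few relators at
scale $r$.

In \S\ref{embed}, we show that every finitely generated metabelian group
embeds in a finitely presented \emph{metabelian} group with \emph{polynomially
bounded} Dehn function. Without the bound, this is the theorem of
{\sc Baumslag}~\cite{Ba} and {\sc Remeslennikov}~\cite{Re}. Without the
requirement that the larger group be metabelian, such embeddings are the
subject of the theorem of {\sc Birget, Ol'shanskii, Rips and
Sapir}~\cite{BORS}. Both properties had been obtained together for solvable
Baumslag-Solitar groups by {\sc Arzhantseva and Osin}~\cite{ArOs}, and for
these and lamplighter groups in \cite{CT1}. To our knowledge, the case of
$\Z\wr\Z$ was open.

Finally, in \S\ref{inter}, we show that the alternative between polynomial and
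exponential \emph{fails} for metabelian groups. We give an explicit finitely
presented group $A\rtimes\Z^{11}$ whose Dehn function is subexponential, but
at least $\exp(n^{4/5})$.

\section{Places and horocyclic products}\label{places}

For $q\in\Z^d$ we write $t^q=t_1^{q_1}\cdots t_d^{q_d}$, and similarly $z^q$,
so that $|z^q|=e^{\langle\hor(z),q\rangle}$. The \emph{support} of a Laurent
polynomial, or of a vector of them, is the set of exponents $q$ that occur
with a non-zero coefficient. Commutators are $[g,h]=ghg^{-1}h^{-1}$.

We shall use the following known result. It combines \cite[Theorem A and
Proposition 2.1]{BS1} with the description of the Bieri-Strebel invariant by
valuations; for the latter see \cite{BS2} and {\sc Bieri and
Groves}~\cite{BG}.

\begin{thm}\label{BS} Let $G$ be finitely generated and as in \eqref{ext}.

{\rm (a)} Let $0\ne\xi\in\R^d$. There is $\la\in1+I$ with
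$\langle\xi,q\rangle<0$ for all $q\in\supp\la$ if and only if no
non-archimedean place $z$ has $\hor(z)\in\R_{>0}\,\xi$.

{\rm (b)} $G$ is finitely presented if and only if no two non-archimedean
places are opposite.
\end{thm}

The set $\hor(V)$ is the amoeba of $V$. Archimedean and non-archimedean
amoebas were studied side by side by {\sc Einsiedler, Kapranov and
Lind}~\cite{EKL}. A \emph{torsion point} of $V$ is a point whose coordinates
are roots of unity.

\begin{thm}\label{main} Let $G$ be finitely presented and as in \eqref{ext}.

{\rm (a)} We always have $\delta_G(n)\lle 2^n$.

{\rm (b)} If $G$ has two opposite places, then $\delta_G(n)\approx2^n$.
Otherwise, $\delta_G(n)\le e^{o(n)}$.

{\rm (c)} If $G$ has no opposite places and every torsion point of $V$ is
isolated in $V$, then $\delta_G$ is bounded by a polynomial.
\end{thm}

The upper bounds will be proved in \S\ref{filling}. If $A$ is a torsion group
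then $V$ is empty, and if $A\otimes\Q$ has finite dimension then $V$ is
finite. Thus we get the following.

\begin{cor} A finitely presented metabelian group whose derived subgroup is a
torsion group has polynomially bounded Dehn function. For a finitely presented
metabelian group of finite torsion-free rank, the Dehn function is either
exponential or polynomially bounded.
\end{cor}

For Baumslag's group, $V$ consists of the points $(x,1+x)$. If $\varphi$ is
the golden ratio, then $x=1/\varphi$ and $x=-\varphi$ give opposite places, in
accordance with \cite{KaRi}.

We now turn to the lower bound. For functions $X,Y:G\to[0,1]$ and a closed
path $w=(g_0,\dots,g_\ell)$ in the Cayley graph, let
$$
\int_w X\,dY=\sum_{j=1}^{\ell}\frac{X(g_{j-1})+X(g_j)}{2}\,
\bigl(Y(g_j)-Y(g_{j-1})\bigr).
$$

\begin{lem}\label{stokes} Consider a van Kampen diagram for $w$ with $N$
cells, each of perimeter at most $C$. Suppose that for each cell, one of
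$X,Y$ changes by at most $\eta$ along every edge of that cell. Then
$|\int_wX\,dY|\le C^2\eta N$.
\end{lem}

\begin{proof}
The integral over $w$ is the sum of the integrals around the cells. Each of
these is at most $C^2\eta$ in absolute value, since it does not change when a
constant is subtracted from $X$.
\end{proof}

Let $z$ be a place over $\K$ with $\hor(z)\ne0$, and regard $\K$ as a
$\Lambda$-module via $z$. By Nakayama's lemma $A\otimes_\Lambda\K\ne0$, so
there is a non-zero $\Lambda$-linear map $\phi:A\to\K$. Choose $\tau\in G$ with
$z^{\pi(\tau)}\ne1$ and set $b(g)=\phi([g,\tau])$. Then
\begin{equation}\label{cocycle}
b(gh)=b(g)+z^{\pi(g)}\,b(h)\AND b|_A=(1-z^{\pi(\tau)})\,\phi\ne0\,.
\end{equation}
Thus $g\mapsto\bigl(\begin{smallmatrix}z^{\pi(g)}&b(g)\\0&1\end{smallmatrix}\bigr)$
is a representation by affine matrices. As in \cite[\S3]{BNW}, we can let it
act on the balls of $\K$. These make up a tree, or hyperbolic $3$-space when
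$\K=\C$, and the logarithm of the radius is a Busemann function. For two
opposite places, a positive combination of the two Busemann functions is
$G$-invariant, so that $G$ acts on a horocyclic product. The loops in the next
proof follow the squares of that product. The use of Stokes' formula is
classical for the group Sol; compare with \cite[Chapter 8]{Ep} and \cite{CT2}.

\begin{pro}\label{lower} If $G$ is finitely presented and has opposite places
$z,z'$, then $2^n\lle\delta_G(n)$.
\end{pro}

\begin{proof}
Let $\hor(z')=-c\,\hor(z)$ and $\chi(g)=\langle\hor(z),\pi(g)\rangle$. Choose
$\tau$ with $\sigma=\chi(\tau)>0$, and let $b,b'$ be associated with $z,z'$ as
in \eqref{cocycle}. Choose $a,a'\in A$ with $b(a)\ne0$ and $b'(a')\ne0$. We
may assume that $\tau,a,a'$ are among the generators. Along an edge at $g$,
the function $b$ changes by at most $Ce^{\chi(g)}$, and $b'$ by at most
$Ce^{-c\chi(g)}$.

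Put $a_n=\tau^na\tau^{-n}$ and $a_n'=\tau^{-n}a'\tau^n$, so that
$|b(a_n)|=e^{\sigma n}|b(a)|$ and $|b'(a_n')|=e^{c\sigma n}|b'(a')|$. Let
$\psi:\R\to[0,1]$ be Lipschitz, with $\psi=0$ on $[0,\frac13]$ and $\psi=1$ on
$[\frac23,\infty)$. Define
$$
X(g)=\psi\bigl(|b(g)|/|b(a_n)|\bigr)\AND
Y(g)=\psi\bigl(|b'(g)|/|b'(a_n')|\bigr).
$$
The null word $w_n=[a_n,a_n']$ has length $8n+4$ and four sides, with corners
$1$, $a_n$, $a_na_n'$, $a_n'$. On the first and third side $\chi\ge0$, so that
$b'$ changes by $O(n)$ along each of them. On the other two $\chi\le0$, and
$b$ changes by $O(n)$. For large $n$ we therefore have $Y=0$, $X=1$, $Y=1$,
$X=0$ on the four successive sides, whence $\int_{w_n}X\,dY=1$.

On any cell, either $\chi\le C$ throughout or $\chi\ge0$ throughout. Hence
Lemma~\ref{stokes} applies with $\eta=O(e^{-\min\{1,c\}\sigma n})$.
\end{proof}

\section{Laurent polynomials with small coefficients}\label{laurent}

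Fix lifts $\tau_1,\dots,\tau_d\in G$ of the standard basis of $\Z^d$, and an
exact sequence of $\Lambda$-modules
\begin{equation}\label{res}
\Lambda^{k''}\xrightarrow{\ \bd'\ }\Lambda^{k'}\xrightarrow{\ \bd\ }
\Lambda^{k}\xrightarrow{\ \ep\ }A\to0
\end{equation}
such that each $[\tau_i,\tau_j]$ is the image of a basis vector of
$\Lambda^k$. In this section and the next, $C$ stands for constants that
depend only on these data.

For a vector $f$ of Laurent series, $\|f\|$ is the supremum and $\|f\|_1$ the
sum of the absolute values of its coefficients. If these are real, $[f]$ is
obtained by rounding each of them to a nearest integer. We write $B(\rho)$ for
the closed Euclidean ball of radius $\rho$ about $0\in\R^d$.
\\[8pt]
{\bf A. Division.}

\begin{dfn} Let $\alpha\ge0$ and $D\ge1$. Property $\Div(\alpha,D)$ means the
following. Whenever $\rho\ge1$ and $f\in\ker\ep$ satisfies
$\supp f\subset B(\rho)$ and $\|f\|\le e^\rho$, there is $h\in\Lambda^{k'}$
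with
$$
\bd h=f\,,\qquad\supp h\subset B(D\rho)\AND\|h\|\le De^{\alpha\rho}\|f\|\,.
$$
\end{dfn}

\begin{pro}\label{division} For every $\alpha>0$ there is $D$ such that
$\Div(\alpha,D)$ holds. If $0\notin\hor(V)$, this is also true for $\alpha=0$.
\end{pro}

We start with a rough estimate. As in \cite{Wa}, it comes from a Gr\"obner
basis.

\begin{lem}\label{rough} If $f\in\ker\ep$ and $\supp f\subset B(\rho)$ with
$\rho\ge1$, then $f=\bd h_0$, where $\supp h_0\subset B(C\rho)$ and
$\|h_0\|_1\le e^{C\rho}\|f\|$.
\end{lem}

\begin{proof}
After multiplying by $(t_1\cdots t_d)^{\lceil\rho\rceil}$, we may assume that
$f$ lies in $M=\ker\ep\cap\Z[t_1,\dots,t_d]^k$. Give the monomial $t^qe_j$ the
weight $\langle\omega,q\rangle+\omega_j'$, where the numbers
$\omega_i,\omega_j'$ are positive and linearly independent over $\Q$. The
leading term of a vector is its term of largest weight, coefficient included.

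Take finitely many elements of $M$ whose leading terms generate the module of
all leading terms. For each subset of them whose leading monomials involve the
same $e_j$, adjoin a combination whose leading monomial is the least common
multiple and whose leading coefficient is the greatest common divisor. We
obtain $g_1,\dots,g_s\in M$ such that the leading term of each non-zero
element of $M$ equals that of some $c\,t^qg_i$, where $c\in\Z$ and $q\ge0$.
Repeated subtraction of such elements reduces $f$ to $0$. All weights that
occur are at most $C\rho$.

Consider the $\ell^1$-norm in which a monomial of weight $w$ has norm $Z^w$.
Fix $Z>1$ so large that for each $g_i$, the non-leading terms together have at
most half the norm of the leading monomial. Then the subtraction of
$c\,t^qg_i$ lowers the norm by at least $|c|/2$. Hence the sum of all the
$|c|$ is at most $e^{C\rho}\|f\|$. It remains to replace each $g_i$ by a fixed
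preimage under $\bd$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{division}]
Let $\theta>0$ and $\Omega=\{z\in(\C^*)^d:|\hor(z)|<\theta\}$. This Reinhardt
domain is logarithmically convex, hence Stein. Its holomorphic functions are
the Laurent series $g=\sum g_qt^q$ for which all the norms
$$
\|g\|_{(s)}=\sum_q|g_q|\,e^{s|q|}\,,\qquad0\le s<\theta\,,
$$
are finite, and these norms define the Fr\'echet topology of $\Hol(\Omega)$.
We use three standard facts; see \cite{Se} and \cite{GuRo}. Local rings of
holomorphic functions are flat over $\Lambda$. On a Stein manifold, taking
global sections of coherent sheaves is exact. The sections of a coherent
subsheaf of $\Hol^k$ form a closed subspace of $\Hol(\Omega)^k$. Together they
show that
$$
\Hol(\Omega)^{k''}\xrightarrow{\ \bd'\ }\Hol(\Omega)^{k'}
\xrightarrow{\ \bd\ }\Hol(\Omega)^{k}
$$
is exact, and that both maps have closed image.

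Below, $K$ stands for constants that may depend on $\theta$. By the open
mapping theorem, there is $s_1<\theta$ such that each $h\in\ker\bd$ equals
$\bd'g$ with $\|g\|_{(\theta/2)}\le K\|h\|_{(s_1)}$. Likewise, there is
$s_2<\theta$ such that each $f$ in the image of $\bd$ equals $\bd h$ with
$\|h\|_{(s_1)}\le K\|f\|_{(s_2)}$.

Let $f\ne0$ be as in the definition of $\Div(\alpha,D)$. We get
$h_1\in\Hol(\Omega)^{k'}$ with
\begin{equation}\label{hone}
\bd h_1=f\AND\|h_1\|\le\|h_1\|_{(s_1)}\le Ke^{\theta\rho}\|f\|\,.
\end{equation}
With $h_0$ from Lemma~\ref{rough}, we have $h_0-h_1=\bd'g$, where
$\|g\|_{(\theta/2)}\le e^{K\rho}$. Taking real parts of all coefficients, we
may assume that $h_1$ and $g$ have real coefficients. The bound on $g$ shows
that $[g]$ is supported in $B(K\rho)$. Now put
$$
h=h_0-\bd'[g]=h_1+\bd'\bigl(g-[g]\bigr).
$$
By the first expression, $h\in\Lambda^{k'}$, $\bd h=f$ and
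$\supp h\subset B(K\rho)$. By the second, $\|h\|\le\|h_1\|+C$. Since
$\|f\|\ge1$, the choice $\theta=\alpha$ proves the first statement.

If $0\notin\hor(V)$, choose $\theta$ such that $\Omega\cap V=\emptyset$. Then
$\bd$ is onto at each point of $\Omega$, so it has a right inverse, given by a
matrix $\Sigma$ over $\Hol(\Omega)$. The solution $h_1=\Sigma f$ satisfies
\eqref{hone}. It also satisfies $\|h_1\|\le K\|f\|$, because the coefficients
of $\Sigma$ are summable. The same rounding now gives $\Div(0,D)$.
\end{proof}

\noindent{\bf B. Pushing into a half-space.}
\\[2pt]
For an integer $r\ge1$, consider the finite set
\begin{equation}\label{Ar}
A_r=\bigl\{\ep(f):f\in\Lambda^k,\ \|f\|\le1,\ \supp f\subset[-r,r]^d\bigr\}.
\end{equation}

\begin{dfn} Let $\beta\ge0$. Property $\Push(\beta)$ means that there is
$P\ge1$ such that each pair of opposite unit vectors contains a vector $\xi$
as follows. For every $r$, each element of $A_r$ equals $\ep(f')$, where
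$$
\|f'\|\le Pe^{\beta r}\AND
\supp f'\subset\bigl\{q\in B(Pr):\langle\xi,q\rangle\le-(2+\sqrt d\,)\,r\bigr\}.
$$
\end{dfn}

\begin{pro}\label{pushing} If $G$ is finitely presented, then $\Push(\beta)$
holds for some $\beta$. If $G$ has no opposite places, it holds for every
$\beta>0$. If in addition $0\notin\hor(V)$, it holds for $\beta=0$.
\end{pro}

Let $\theta\ge0$. We call a unit vector $\xi$ \emph{$\theta$-good} if there
are $\la\in1+I$, $\mu\in1+\Q I$ and $\kappa>0$ such that
\begin{equation}\label{good}
\langle\xi,q\rangle<-\kappa\ \text{ for all }q\in\supp\la\cup\supp\mu\,,
\AND\|\mu\|_1\le e^{2\theta\kappa}.
\end{equation}
The proof of the next lemma adapts a Banach algebra argument from the study of
expansive half-spaces by {\sc Einsiedler, Lind, Miles and Ward}~\cite{ELMW}.

\begin{lem}\label{gelfand} Let $\xi$ be a unit vector. Suppose that no
non-archimedean place has $\hor(z)\in\R_{>0}\,\xi$, and that
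$s\xi\notin\hor(V)$ for all $s\ge\theta$. Then $\xi$ is $\theta$-good.
\end{lem}

\begin{proof}
Let $\la$ be as in Theorem~\ref{BS}(a), and let
$H=\{q\in\Z^d:\langle\xi,q\rangle\le0\}$. The complex series supported in $H$
with finite norm $\sum|g_q|e^{\theta\langle\xi,q\rangle}$ form a commutative
Banach algebra $\mathcal B$ with unit. We claim that $I\cap\mathcal B$
generates its unit ideal.

If not, some character $\phi$ of $\mathcal B$ vanishes on $I\cap\mathcal B$.
As $\phi(\la)=1$, there is $q_0$ with $\langle\xi,q_0\rangle<0$ and
$\phi(t^{q_0})\ne0$. For $q\in H$ and large $N$ we have $Nq_0-q\in H$, so that
$\phi(t^q)\ne0$. Therefore $\phi(t^q)=z^q$ for some $z\in(\C^*)^d$. Every
element of $I$ is moved into $\mathcal B$ by a power of $t^{q_0}$, whence
$z\in V$. Since characters have norm $1$, we have
$\langle\hor(z)-\theta\xi,q\rangle\le0$ for all $q\in H$. This means that
$\hor(z)=s\xi$ with $s\ge\theta$, a contradiction.

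Thus $1=\sum b_ig_i$ with $b_i\in\mathcal B$ and $g_i\in I\cap\mathcal B$.
Approximate the real parts of the $b_i$ by finitely supported
$b_i'\in\mathcal B$ with rational coefficients. If the approximation is close
enough, then $\mu_0=\la\,(1-\sum b_i'g_i)\in1+\Q I$ has norm at most $1$ in
$\mathcal B$. Choose $\kappa>0$ such that
$-\kappa\le\langle\xi,q\rangle<0$ on $\supp\mu_0$.

Starting with the polynomial $1$, multiply all terms with
$\langle\xi,q\rangle\ge-\kappa$ by $\mu_0$, and repeat until no such terms
remain. This takes finitely many rounds and does not increase the norm. The
result $\mu\in1+\Q I$ satisfies $-2\kappa\le\langle\xi,q\rangle<-\kappa$ on
its support, so that $\|\mu\|_1\le e^{2\theta\kappa}$. Finally, replace $\la$
by a high power.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pushing}]
Note that \eqref{good} is an open condition on $\xi$. Each pair of opposite
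unit vectors contains a $\theta$-good one in the following three cases. If $G$
is finitely presented, this holds for some $\theta$, by Theorem~\ref{BS} and
compactness, with $\mu=\la$. If there are no opposite places, it holds for all
$\theta>0$ by Lemma~\ref{gelfand}. If also $0\notin\hor(V)$, it holds for
$\theta=0$.

We deduce $\Push(\beta)$ with $\beta=(4+4\sqrt d\,)\theta$. By compactness,
only finitely many triples $(\la,\mu,\kappa)$ are needed. For each of them,
choose an integer $N\ge1$ with $\nu=N(\la-\mu)\in I$. Given $f$ as in
\eqref{Ar}, let $j=\lceil(2+2\sqrt d\,)r/\kappa\rceil$ and
$g=N^{-1}\sum_{i=0}^{j-1}\la^i\mu^{j-1-i}f$. Then $\nu g=\la^jf-\mu^jf$, and we
put
$$
f'=\la^jf-\nu\,[g]=\mu^jf+\nu\,\bigl(g-[g]\bigr).
$$
By the first expression, $f'\in\Lambda^k$ and $\ep(f')=\ep(f)$. By the second,
$\|f'\|\le e^{2\theta\kappa j}+\|\nu\|_1$. Each point of $\supp f'$ is the sum
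of a point of $\supp f$ and $j$ points of $\supp\la\cup\supp\mu$. Hence $f'$
has the required properties, with a suitable $P$.
\end{proof}

\section{Filling at all scales}\label{filling}

For $r\ge1$, we use the finite generating set
$$
S_r=A_r\cup\{\tau_i^{\,j}:1\le i\le d,\ 1\le j\le r\}
$$
of $G$. All our upper bounds come from the following estimate.

\begin{pro}\label{upper} Suppose that $\Div(\alpha,D)$ and $\Push(\beta)$
hold. Then $G$ has a finite presentation on $S_1$, and for each such
presentation there is $K$ with
$$
\delta_G(n)\le K\,n^K\exp\bigl(C(\alpha+\beta D)\,n\bigr).
$$
Here $C$ does not depend on $\alpha$, $\beta$, $D$ or $P$.
\end{pro}

The relators at scale $r$ will be all null words of length at most $m$ in the
free group on $S_r$. The number $m$ is independent of $r$ and will be chosen
in part B. We write $\Area_r$ for the corresponding area, which a priori may
be infinite. Transforming $w$ into $w'$ at \emph{cost} $N$ means that
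$\Area_r(w'w^{-1})\le N$. In this section, constants $K$ may depend on
$\alpha,\beta,D,P$ and $m$, while constants $C$ may not. Neither kind depends
on $r$.
\\[8pt]
{\bf A. Collecting lamps.}
\\[2pt]
Fix $r$. An \emph{$A$-letter} is an element of $A_r$ or its formal inverse.
Let $T_i$ be the letter $\tau_i^{\,r}$. For a word $v$ in the $T_i^{\pm1}$,
let $\bar v\in\Z^d$ be its vector of exponent sums, and for $p\in\Z^d$ let
$W_p=T_1^{p_1}\cdots T_d^{p_d}$. A \emph{lamp} at the \emph{site} $p$ is a word
$W_p\,a\,W_p^{-1}$, where $a$ is an $A$-letter.

A \emph{brick} is a vector of Laurent polynomials whose coefficients are $0$
or $1$ and whose support lies in a single \emph{tile} $rp+[0,r)^d$. If
$f\in\Lambda^k$ is such a brick, then $\ep(f)$ is represented by a lamp at
$p$. Any vector $f$ is a signed sum of bricks, with at most $2\|f\|$ bricks in
each tile that meets $\supp f$, and none in the others.

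We also note that
\begin{equation}\label{comm}
[\tau_i^{\,a},\tau_j^{\,b}]=\frac{t_i^a-1}{t_i-1}\cdot\frac{t_j^b-1}{t_j-1}
\cdot[\tau_i,\tau_j]\in A_r\qquad\text{for }|a|,|b|\le r\,.
\end{equation}
Let $c_r(R)$ be the maximum of $1$ and of all
$\Area_r\bigl([a,W_p\,b\,W_p^{-1}]\bigr)$, where $a,b$ are $A$-letters and
$|p|\le R$.

\begin{lem}\label{straight} Let $m\ge5$, and let $v$ be a word of length
$\ell$ in the $T_i^{\pm1}$ such that $|\bar v'|\le R$ for every suffix $v'$.
Then, for every $A$-letter $a$, the word $vav^{-1}$ can be transformed into
$W_{\bar v}\,a\,W_{\bar v}^{-1}$ at cost $3\ell^2c_r(R)$.
\end{lem}

\begin{proof}
Write $v=xv'$ with $x=T_i^{\pm1}$. By induction, first replace $v'$ by
$W_{\bar v'}$. Then move $x$ to the right, past the letters $y=T_j^{\pm1}$ with
$j<i$. For each interchange, replace $xy$ by $yxe$ on the left of $a$, where
$e=[x^{-1},y^{-1}]\in A_r$, and make the inverse replacement on the right.
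This costs $2$. Between $e$ and $e^{-1}$ there now stands a lamp with site in
$B(R)$, so that these two letters can be removed at cost $c_r(R)$. There are
fewer than $\ell$ interchanges.
\end{proof}

The \emph{radius} of a word is the maximum of $|\pi(g)|$ over its prefixes
$g$.

\begin{lem}\label{collect} There are $m_0,C_1\ge1$, depending only on the data
in \eqref{res}, with the following property. Suppose that $m\ge m_0$ and that
$\Div(\alpha,D)$ holds. If $R\ge1$ and $w$ is a null word over $S_r$ with
radius at most $Rr$ and length $\ell\le e^{Rr}$, then
$$
\Area_r(w)\le(C_1D\ell R)^{C_1}\,e^{C_1\alpha Rr}\,c_r(C_1DR)\,.
$$
\end{lem}

\begin{proof}
All relators used below have length at most $C$, and this determines $m_0$.

\smallskip
\underline{Step 1: passing to the lattice $r\Z^d$.}\quad
Let $w=s_1\cdots s_\ell$, and write $\pi(s_1\cdots s_j)=rp_j+q_j$ with
$q_j\in[0,r)^d$. Let $\sigma_j$ be the word of length at most $d$ that spells
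$\tau_1^{q_{j,1}}\cdots\tau_d^{q_{j,d}}$. In the free group,
$w=\prod_j\sigma_{j-1}s_j\sigma_j^{-1}$. Reordering the letters of the $j$-th
factor by means of \eqref{comm}, we see that it equals
$\ep(f)\,W_{p_j-p_{j-1}}$ in $G$, where $\|f\|\le C$ and
$\supp f\subset B(Cr)$. Since $f$ is a signed sum of at most $C$ bricks, one
relator turns this factor into a word of length at most $C$ in $A$-letters and
the $T_i^{\pm1}$. The new word has length at most $C\ell$ and radius at most
$CRr$.

\smallskip
\underline{Step 2: passing to lamps.}\quad
The new word is freely equal to a product of words $W_p\,x\,W_{p'}^{-1}$, one
for each of its letters $x$. If $x$ is an $A$-letter, then $p'=p$ and this is
a lamp. If $x=T_i^{\pm1}$, then $p'=p+\bar x$, and we move $x$ to the left
past the letters $y=T_j^{\pm1}$ of $W_p$ with $j>i$. Each interchange replaces
$yx$ by $exy$, where $e=[y,x]\in A_r$. As every prefix of $W_p$ has the form
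$W_{p''}$, the letter $e$ splits off freely as a lamp. Altogether, at cost
$C\ell R$, we obtain a product of at most $C\ell R$ lamps with sites in
$B(CR)$.

From here on, all sites will lie in $B(CDR)$, and we use only two operations.
\begin{enumerate}
\item[(i)] Interchange two adjacent lamps.
\item[(ii)] Insert or delete a null product of at most $C$ lamps whose sites
are within distance $C$ of one site $p$.
\end{enumerate}
Each costs at most $C(DR)^2c_r(CDR)$. For (i), with sites $p$ and $p'$,
conjugate by $W_p^{-1}$ and apply Lemma~\ref{straight} to $W_p^{-1}W_{p'}$.
For (ii), use that lemma to replace each $W_{p+p'}$ by $W_pW_{p'}$. The
product then becomes a conjugate of a relator.

\smallskip
\underline{Step 3: division.}\quad
By (ii), replace each lamp by at most $C$ lamps that belong to signed bricks.
The signed sum $f$ of all these bricks lies in $\ker\ep$. It satisfies
$\|f\|\le C\ell R$ and $\supp f\subset B(CRr)$. We can thus apply
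$\Div(\alpha,D)$ with $\rho=CRr$, and write $f=\bd h$.

Decompose $h$ into at most $C(DR)^d\|h\|$ signed bricks $h_j$. Each
$-\bd h_j$ is a signed sum of at most $C$ bricks in nearby tiles, and the
product of the corresponding lamps is null. Append all these products by (ii).
We now have a product of
$$
N\le(CD\ell R)^Ce^{C\alpha Rr}
$$
lamps, and their bricks have signed sum $0$ in $\Lambda^k$.

\smallskip
\underline{Step 4: cancellation.}\quad
If a positive and a negative brick have a monomial in common, then they lie in
the same tile. Bring their lamps together by (i), and remove all common
monomials from both bricks by (ii). Bricks only shrink, so this happens at
most once for each pair. At the end all bricks are $0$, and their lamps can be
deleted. We have used at most $CN^3$ operations, and the lemma follows.
\end{proof}

\noindent{\bf B. Commutators and change of scale.}
\\[2pt]
Now assume $\Div(\alpha,D)$ and $\Push(\beta)$. Let $\xi$ be a unit vector as
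in $\Push(\beta)$, and let $b$ be an $A$-letter. Cutting $f'$ into bricks, we
obtain an equality in $G$ of the form
\begin{equation}\label{expand}
b=\prod_{j=1}^{N}W_{p_j}b_jW_{p_j}^{-1}\,,\qquad N\le Ke^{\beta r},\quad
|p_j|\le P+\sqrt d\,,\quad\langle\xi,p_j\rangle\le-2\,,
\end{equation}
where the $b_j$ are $A$-letters and $K$ depends only on $P$ and $d$.

Choose $R_1\ge(P+\sqrt d\,)^2$ so large that, for every $r$, the null word
expressing \eqref{expand} has length at most $e^{R_1r}$. Its radius is at most
$R_1r$. Then \emph{fix} $m\ge\max\{m_0,R_1\}$ so large that all commutators in
the definition of $c_r(C_1DR_1)$ are relators. By Lemma~\ref{collect}, the
relation \eqref{expand} has area at most
\begin{equation}\label{expandcost}
K\exp\bigl(C_1(\alpha m+\beta)\,r\bigr).
\end{equation}

The next proof is the induction of \cite{BS1}, with step length $r$.

\begin{lem}\label{commutators} For each $R\ge0$ there is $K_R$, independent of
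$r$, such that
$$
c_r(R)\le K_R\exp\bigl(C_1(\alpha m+\beta)\,r+\beta Rr\bigr).
$$
\end{lem}

\begin{proof}
Consider $[a,vbv^{-1}]$ with $v=W_p$. It is a relator if $|p|\le R_1$, so let
$|p|>R_1$. Its area is the same as that of $[b,v^{-1}av]$. Allowing
$v=W_p^{\pm1}$, we may therefore assume that \eqref{expand} is available for
$\xi=\bar v/|\bar v|$. Substitute \eqref{expand} for both occurrences of $b$.
It remains to commute $a$ with each of the $N$ words
$(vW_{p_j})\,b_j\,(vW_{p_j})^{-1}$.

Let $v'$ be a suffix of $vW_{p_j}$. Each coordinate of $\bar v'$ lies in the
interval spanned by $0$ and the corresponding coordinates of $p_j$ and
$\bar v+p_j$. Hence
$$
|\bar v'|^2\le|\bar v+p_j|^2+|p_j|^2\le|p|^2-4|p|+2R_1\le(|p|-1)^2.
$$
By Lemma~\ref{straight}, each of the $N$ commutations costs at most
$K|p|^2c_r(|p|-1)$. Together with \eqref{expandcost}, this gives
$$
c_r(R)\le K\exp\bigl(C_1(\alpha m+\beta)\,r\bigr)+KR^2e^{\beta r}c_r(R-1)
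$$
for $R>R_1$. The lemma follows by induction on $\lceil R\rceil$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Decomposition into bricks shows that each element of $S_{2r}$ is represented
by a word over $S_r$ of length at most $C_2$, where $C_2\ge1$ depends only on
$d$. We apply Lemma~\ref{collect} with the fixed value $R=C_2m$, and estimate
$c_r(C_1DR)$ by Lemma~\ref{commutators}. Every null word $w$ over $S_r$ with
radius at most $C_2mr$ and length $\ell\le C_2mr$ then satisfies
\begin{equation}\label{onescale}
\Area_r(w)\le K\ell^{C_1}e^{\gamma mr},\qquad\text{where}\quad
\gamma=C(\alpha+\beta D)\,.
\end{equation}

Substitute the above words for the letters of $S_{2r}\setminus S_r$, and leave
the letters of $S_r$ unchanged. A relator at scale $2r$ becomes a null word
over $S_r$ of length at most $C_2m$, to which \eqref{onescale} applies.
Consequently
\begin{equation}\label{twoscales}
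\Area_r(w)\le Ke^{\gamma mr}\Area_{2r}(w)
\end{equation}
for every null word $w$ over $S_r$.

Finally, let $w$ be a null word over $S_1$ of length $n>m$. Choose $r=2^j$
with $n\le mr<2n$. Use \eqref{onescale} at scale $r$, and then
\eqref{twoscales} $j$ times. We obtain
$$
\Area_1(w)\le K^{j+1}n^{C_1}\exp\bigl(\gamma m(1+2+\dots+2^j)\bigr)
\le K^{j+1}n^{C_1}e^{4\gamma n}.
$$
Since $2^j<2n$, the factor $K^{j+1}$ is bounded by a polynomial in $n$. In
particular, the relators at scale $1$ present $G$. Passing to another finite
presentation on $S_1$ changes areas at most by a constant factor.
\end{proof}

\noindent{\bf C. Conclusion.}
\\[2pt]
Two more lemmas take care of the complex places with $\hor(z)=0$.

\begin{lem}\label{unitary} If $G$ has no opposite places, then
$U=\{z\in V:\hor(z)=0\}$ is a finite, Galois invariant set of torsion points.
\end{lem}

\begin{proof}
Let $I^*$ be the image of $I$ under $t^q\mapsto t^{-q}$. If $z\in U$, then
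$z^{-1}=\bar z\in V$, so that $z$ is a zero of $I+I^*$. Conversely, if a place
$z$ is a zero of $I+I^*$, then $z^{-1}$ is also a place, and the hypothesis
forces $\hor(z)=0$. Thus $U$ is the complex zero set of $I+I^*$. It is
compact, hence finite, and it is defined over $\Q$. For $z\in U$, each
absolute value of the number field generated by its coordinates yields a place
that is a zero of $I+I^*$. So all absolute values of these coordinates are
$1$, and Kronecker's theorem applies.
\end{proof}

The following is well known.

\begin{lem}\label{central} Let $\langle c\rangle$ be central in a group $E$.
If $E/\langle c\rangle$ is finitely presented with polynomially bounded Dehn
function, then so is $E$.
\end{lem}

\begin{proof}
Present $E$ by stating that $c$ is central, that it has its given order, and
that each relator of the quotient equals a certain power of $c$. In a null
word of length $n$, move the letters $c^{\pm1}$ to the end, at cost $n^2$. By
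van Kampen's lemma, the rest is freely a product of
$N\le\delta_{E/\langle c\rangle}(n)$ conjugates of relators of the quotient,
with conjugators of length $O(N+n)$. Each factor can be turned into a bounded
power of $c$ at cost $O(N+n)$. The null power of $c$ that remains has area
$O(N+n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) By Propositions \ref{division} and \ref{pushing}, there are
$\alpha,D,\beta$ for which Proposition~\ref{upper} applies.

(b) If there are opposite places, combine (a) with Proposition~\ref{lower}.
Otherwise, let $\alpha>0$ be arbitrary. Choose first $D$ with
$\Div(\alpha,D)$, and then $\beta=\alpha/D$. Since $\Push(\beta)$ holds, we
get $\limsup\frac1n\log\delta_G(n)\le2C\alpha$.

(c) If the set $U$ of Lemma~\ref{unitary} is empty, we can take
$\alpha=\beta=0$, and $\delta_G$ is polynomially bounded.

In general, the points of $U$ are isolated in $V$ by hypothesis. Hence $U$ and
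$V\setminus U$ are disjoint algebraic sets defined over $\Q$, and there is
$g\in\Lambda$ which vanishes on $V\setminus U$ and nowhere on $U$. Choose $N$
such that the ideal $J=(t_1^N-1,\dots,t_d^N-1)$ vanishes on $U$. By the
Nullstellensatz, $N'g^jJ^j\subset I$ for some integers $N',j\ge1$.

The submodule $A_0=\{a\in A:J^ja=0\}$ is a finitely generated abelian group,
because $\Lambda/J^j$ is one. The quotient $A/A_0$ is annihilated by $I$ and
by $N'g^j$. Thus the places of $G/A_0$ are places of $G$, and none of them
lies in $U$. By the case already treated, $G/A_0$ has polynomially bounded
Dehn function. The finite index subgroup $\pi^{-1}(N\Z^d)$ acts trivially on
the factors of the series $A_0\supset JA_0\supset\dots\supset J^jA_0=0$.
Finitely many applications of Lemma~\ref{central} complete the proof.
\end{proof}

\section{An embedding theorem}\label{embed}

\begin{thm}\label{embedding} Every finitely generated metabelian group embeds
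in a finitely presented metabelian group whose Dehn function is bounded by a
polynomial.
\end{thm}

We use Baumslag's construction \cite{Ba}, and in addition we let two primes
act by multiplication. The second device is modelled on the groups of
\cite{ArOs} and \cite{CT1}, such as $\Z[\frac16]\rtimes\Z^2$.

\begin{lem}\label{tripod} Let $f\in\Z[t]$ be monic of degree $e\ge1$, with
$f(0)=1$. As $x$ ranges over elements of non-archimedean fields with
$xf(x)\ne0$, no two of the vectors $\bigl(\log|x|,\log|f(x)|\bigr)$ are
opposite.
\end{lem}

\begin{proof}
According to whether $|x|<1$, $|x|=1$ or $|x|>1$, the vector is a non-negative
multiple of $(-1,0)$, $(0,-1)$ or $(1,e)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embedding}]
Let $\Gamma$ be the given group, $Q=\Gamma/\Gamma'$, and let $\mathfrak g$ be
the augmentation ideal of $\Z\Gamma$. The $\Z Q$-module
$M=\Z Q\otimes_{\Z\Gamma}\mathfrak g$ is finitely generated. The Magnus
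homomorphism $g\mapsto\bigl(1\otimes(g-1),g\Gamma'\bigr)$ embeds $\Gamma$ in
$M\rtimes Q$, since $\Gamma'$ is abelian; see \cite[\S VI.6]{HiSt}.

Let $t_1,\dots,t_s$ be a basis of a free abelian subgroup of finite index in
$Q$. The module $M$ has finitely many associated primes. Each of them contains
at most one prime number. For each $i$, it also contains at most one of the
elements $1+t_i+\dots+t_i^{p-1}$ with $p$ prime, because any two of these
generate the unit ideal. Hence there are primes $p_1\ne p_2$ and a polynomial
$f=1+t+\dots+t^{p-1}$ such that $p_1p_2f(t_1)\cdots f(t_s)$ acts injectively
on $M$. Let $A\supset M$ be the localization at this element.

Then $\Gamma$ embeds in $A\rtimes(Q\times\Z^{s+2})$, where the new generators
act as $f(t_1),\dots,f(t_s),p_1,p_2$. This group has the finitely generated
subgroup $G=A\rtimes\Z^{2s+2}$ of finite index. The places of $G$ have the
form
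$$
z=\bigl(x_1,\dots,x_s,\ f(x_1),\dots,f(x_s),\ p_1,p_2\bigr).
$$
At a complex place, the last two coordinates of $\hor(z)$ are both positive.
At a non-archimedean place they are $\le0$, and at least one of them is $0$.
Hence $0\notin\hor(V)$, and no complex place belongs to an opposite pair. For
two opposite non-archimedean places, the last two coordinates would vanish,
and so would all others by Lemma~\ref{tripod}. This is impossible.
Theorems \ref{BS}(b) and \ref{main}(c) now apply to $G$.
\end{proof}

For example, $\Z[t^{\pm1},(1+t)^{-1},\frac16]\rtimes\Z^4$, with generators
acting as $t$, $1+t$, $2$ and $3$, has polynomially bounded Dehn function. It
contains $\Z\wr\Z$ as well as Baumslag's group.

\section{An intermediate Dehn function}\label{inter}

\begin{thm}\label{intermediate} There is a finitely presented metabelian group
$G=A\rtimes\Z^{11}$ with
$$
\exp\bigl(n^{4/5}\bigr)\lle\delta_G(n)\AND\delta_G(n)\le e^{o(n)}.
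$$
\end{thm}

The group will have no opposite places. It will, however, have places $z$ near
the torsion point $(1,\dots,1)$ that are opposite to other places up to an
error which is exponentially small in terms of $1/|\hor(z)|$.
\\[8pt]
{\bf A. The group.}
\\[2pt]
Let $\im$ be the complex unit, $g(u)=1-u^4+u^8$, and
$$
F(u)=\Bigl(1+u\,,\ g(u)\,,\ \frac{g(u)}{1-u^4}\,,\ \frac{1+u}{1-\im u}\,,\
\frac{1-u}{1+\im u}\Bigr).
$$
Note that $F(0)=(1,1,1,1,1)$. We set $A=M\oplus M'$, where
$$
M=\Z[\im]\Bigl[u,\frac1{(1-u^4)g(u)}\Bigr],\qquad
M'=\Z[\im]\Bigl[x,y,\frac1{2x(1+x)y(1-y^4)g(y)}\Bigr].
$$
The variables $t_1,\dots,t_{11}$, grouped into blocks of sizes $5$, $5$ and
$1$, act by multiplication with
\begin{equation}\label{action}
\begin{aligned}
&\bigl(F(u)\,;\ 1,1,1,1,1\,;\ 1\bigr)&&\text{on }M\,,\\
&\bigl(x,y,\tfrac12,1,1\,;\ F(y)\,;\ 1+x\bigr)&&\text{on }M'.
\end{aligned}
\end{equation}
Each of $M$ and $M'$ is generated over $\Lambda$ by $1$ and $\im$, so that
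$G=A\rtimes\Z^{11}$ is finitely generated. For the same reason, after a finite
extension of $\K$, the places of $G$ are just the specializations of the two
lines of \eqref{action}. We speak of places of the first and second kind. Over
$\C$ we may assume, after complex conjugation, that $\im$ has its usual
meaning.

Let $L(u)=\hor\bigl(F(u)\bigr)\in\R^5$, with coordinates $L_1,\dots,L_5$. Here
$u$ is complex, or lies in a non-archimedean field with a chosen root $\im$ of
$-1$, and $(1-u^4)g(u)\ne0$.

\begin{lem}\label{five} {\rm (a)} No two of the vectors $L(u)$ are opposite.

{\rm (b)} If $L_2(u)\ge0$, $L_3(u)\le0$ and $L_4(u)=0$, then $L(u)=0$.
Moreover, $u=0$ in the complex case, and $|u|\le1$ in the non-archimedean
case.
\end{lem}

\begin{proof}
Put $f_k=1+\im^ku$ and $l_k=\log|f_k|$ for $k\in\Z/4\Z$, and
$l_g=\log|g(u)|$. Then $L(u)$ is the image of $(l_0,l_1,l_2,l_3,l_g)$ under a
fixed invertible linear map. For complex $u=a+b\,\im$, the numbers
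$|f_0|^2,\dots,|f_3|^2$ are obtained by adding to $1+|u|^2$ the numbers
\begin{equation}\label{four}
2a\,,\quad-2b\,,\quad-2a\,,\quad2b\,.
\end{equation}

(a) Suppose that $L(u)$ and $L(u')$ are opposite. In particular $u,u'\ne0$.

\smallskip
\underline{Case 1: both are complex.}\quad
The quantities $l_0-l_1$, $\ l_0-l_3$ and
$l_1+l_3-l_0-l_2=\log|1+u^2|-\log|1-u^2|$ have the signs of $a+b$, $\ a-b$ and
$a^2-b^2$, respectively. All three signs are reversed on passing to $u'$.
Since the third is the product of the first two, it must be $0$. Then
$l_0+l_1+l_2+l_3=\log(1+|u|^4)>0$, and the same holds for $u'$, a
contradiction.

\smallskip
\underline{Case 2: $u$ is complex and $u'$ is not.}\quad
We have $f_{k+2}=-\im f_k+(1+\im)f_{k+1}$. By the ultrametric inequality, of
any two consecutive $l_k(u')$ at least one is maximal. Hence the maximum is
attained at two indices $k$ and $k+2$. The minimum of the $l_k(u)$ is then
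attained at the same two indices. By \eqref{four}, this forces $u=0$.

\smallskip
\underline{Case 3: both are non-archimedean.}\quad
If $|u|>1$, then $l_0,\dots,l_3,l_g$ are all positive. If $|u|\le1$, they are
all $\le0$, and at least one is $0$, since $g(u)+u^4(1-u^4)=1$. No two such
vectors are opposite.

\smallskip
(b) In the complex case, $L_4=0$ means that $a=b$. Then $1-u^4=1+4a^4$ and
$g(u)=1+4a^4+16a^8$, so that $L_3\le0$ gives $u=0$. In the non-archimedean
case, $|u|>1$ would give $L_3=4\log|u|>0$. Thus $|u|\le1$, and
$1\le|g(u)|\le|1-u^4|\le1$. Hence $l_0,\dots,l_3,l_g$ all vanish.
\end{proof}

\begin{pro}\label{noopp} The group $G$ has no opposite places.
\end{pro}

\begin{proof}
The vectors $\hor(z)$ of the first and second kind are
$$
\bigl(L(u)\,;\,0\,;\,0\bigr)\AND
\bigl(\log|x|,\log|y|,-\log|2|,0,0\,;\ L(y)\,;\ \log|1+x|\bigr).
$$
Suppose that two of them are opposite. By Lemma~\ref{five}(a), at least one is
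of the second kind, and both have middle block $0$. Since $y\ne0$,
Lemma~\ref{five}(b) shows that a place of the second kind with $L(y)=0$ is
non-archimedean, with $|y|\le1$. Its second coordinate is therefore $\le0$,
its third is $\ge0$, and its fourth is $0$.

If the other place is of the first kind, then Lemma~\ref{five}(b) gives
$L(u)=0$, a contradiction. If both are of the second kind, then all
coordinates vanish except for the first and the last. This contradicts
Lemma~\ref{tripod}.
\end{proof}

\noindent{\bf B. Almost opposite places.}

\begin{proof}[Proof of Theorem \ref{intermediate}]
Finite presentability and the upper bound follow from
Proposition~\ref{noopp} and Theorems \ref{BS}(b) and \ref{main}(b).

For the lower bound, we take as generators the basis $\tau_1,\dots,\tau_{11}$
of $\Z^{11}$ and the elements $1,\im$ of each of $M$ and $M'$. Let $a$ and
$a'$ be the elements $1$ of $M$ and $M'$, respectively, and let $N$ be the
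area of
$$
w_n=\bigl[\tau_1^{\,n}a\,\tau_1^{-n},\ \tau_1^{-n}a'\,\tau_1^{\,n}\bigr]
$$
in a fixed finite presentation. Below, $n$ is large, and $C$ does not depend
on $n$.

Put $s=n^{-1/5}$, and let $z$ be the place of the first kind with
$u=(1+\im)s$. Then $L(u)=(c_1,c_2,c_3,0,0)$, where
$$
c_1\sim s\,,\qquad c_2\sim4s^4\,,\qquad c_3\sim16s^8\qquad\text{as }n\to\infty\,.
$$
Let $\kappa=(\log2)/c_3\ge1$, and let $z'$ be the complex place of the second
kind with $x=e^{-\kappa c_1}$ and $y=e^{-\kappa c_2}$. We have $0<x<y$ and
\begin{equation}\label{sizes}
nc_1\sim n^{4/5}\AND\log(1/y)\sim\tfrac14(\log2)\,n^{4/5}.
\end{equation}
The first block of $\hor(z')$ is exactly $-\kappa L(u)$, and the other two are
$O(y)$. That is,
\begin{equation}\label{almost}
\bigl|\hor(z')+\kappa\,\hor(z)\bigr|\le Cy\,.
\end{equation}

For $h\in G$, let $b(h)$ and $b'(h)$ be the values of its $M$-component at $u$
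and of its $M'$-component at $(x,y)$. Define
$$
X=\min\bigl\{1,\ e^{-nc_1}|b|\bigr\}\AND
Y=\min\bigl\{1,\ e^{-n\kappa c_1}|b'|\bigr\}.
$$
Along $w_n$, the pair $(X,Y)$ takes the successive values $(0,0)$, $(1,0)$,
$(1,1)$, $(0,1)$, $(0,0)$. Thus $\int_{w_n}X\,dY=1$.

Suppose that $N+n\le1/y$, and consider a van Kampen diagram for $w_n$ with $N$
cells. It is connected and has at most $C(N+n)$ edges, so each of its vertices
$h$ satisfies $|\pi(h)|\le C/y$. Write $\chi(h)=\langle\hor(z),\pi(h)\rangle$.
By \eqref{almost}, along an edge at $h$ the functions $X$ and $Y$ change by at
most
$$
e^{\chi(h)-nc_1}\AND Ce^{-\kappa\chi(h)-n\kappa c_1},
$$
respectively. On each cell, either $\chi\le C$ throughout or $\chi\ge0$
throughout. Lemma~\ref{stokes} applies with $\eta=Ce^{-nc_1}$, and gives
$N\ge e^{nc_1}/C$.

In any case, therefore, $N+n\ge\min\{1/y,\ e^{nc_1}/C\}$. Since $w_n$ has
length $8n+4$, the theorem follows from \eqref{sizes}.
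\end{proof}

\begin{rmk} (a) We have not determined the exact Dehn function of this group.
More generally, suppose that there are no opposite places, but that $V$ has a
non-isolated torsion point. Then Theorem~\ref{main} gives only a
subexponential bound, and we do not know for which of these groups the Dehn
function is polynomially bounded.
\\[4pt]
(b) The degree of the polynomial in Theorem~\ref{embedding} depends on the
group. For solvable Baumslag-Solitar groups and lamplighter groups, degree $2$
can be achieved \cite{CT1}. Our method does not decide whether this is always
possible.
\end{rmk}

\end{document}
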